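\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\Poly}{\operatorname{Poly}}
\newcommand{\bD}{{\mathbf \Delta}}
\newcommand{\eps}{\epsilon}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Density of cusps]{Density of cusps in the boundaries of hyperbolic components}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In \cite{Mc1}, C.~McMullen proved that cusps are dense in the boundary of Bers' embedding of Teichm\"uller space. He conjectured (see \cite{Mc2}) that the same is true of its counterpart in polynomial dynamics. This is the central hyperbolic component $\cH_d$, which consists of the polynomials of degree $d$ whose critical points all lie in the immediate basin of one attracting fixed point. A cusp is a geometrically finite polynomial with a parabolic cycle.

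For $d=2$ the boundary is the main cardioid, and the conjecture is evident. For $d\geq 3$ the boundary is a fractal. Its cubic case and certain slices were studied in \cite{PT,Ro}, and its geometrically finite points in \cite{Luo}. The closest result known to us is due to J.~Cao, X.~Wang and Y.~Yin \cite{CWY} (see also \cite{GWW}). They showed that cusps are dense in a subset of $\partial\cH_d$ of full Hausdorff dimension, working in the part of the boundary where the fixed point is still attracting.

The conjecture bears on the scope of parabolic renormalization. When a parabolic basin contains a single simple critical point, its \'Ecalle--Voronin map has a universal covering structure \cite{Sh,IS,LY}, which governs the bifurcations of the parabolic point. One would like to know whether parameters of this kind occur everywhere on the boundary of a hyperbolic component.

In this paper we prove McMullen's conjecture in every degree, with cusps of exactly this kind. More generally, we show that geometrically finite maps are dense in the boundary of every bounded hyperbolic component of polynomials. We also show that for $d\geq 3$ the maps whose fixed point has become indifferent are nowhere dense in $\partial\cH_d$. We do not treat rational maps or components with escaping critical points.

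The proof has two independent halves. The first shows that a cycle which attracts two critical points cannot be indifferent on an open piece of the boundary. It uses radial limits of linearizing coordinates, as in \cite{Yo,ABC}, and the explosion of parabolic points, as in \cite{BC}. The second half moves one critical orbit to the boundary of its basin by quasiconformal surgeries whose supports have exponentially small area. Controlling a long deformation by the smallness of its support is the strategy of \cite{Mc1}, and our puzzle pieces are of the type used in \cite{RY}. We need neither rigidity theorems nor the a priori bounds for neutral polynomials of \cite{DLZ}.

\section{Hyperbolic components and their boundaries}

\subsection{Basic facts about families of polynomials}
We fix $d\geq 2$ and denote by $\Poly\cong\CC^{d-1}$ the space of monic centered polynomials with marked critical points:
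$$f(z)=b+d\int_0^z\prod_{i=1}^{d-1}(w-c_i)\,dw,\qquad c_1+\dots+c_{d-1}=0.$$
Forgetting the marking, or passing to conjugacy classes, is a finite branched covering, so our results carry over to those spaces.

By a \emph{hyperbolic component} $\cH$ we always mean a bounded one: a connected component of the set of $f$ whose critical points all converge to attracting cycles in $\CC$. We write $J(f)$ and $K(f)$ for the Julia set and the filled Julia set. A polynomial is \emph{geometrically finite} if its critical points in $J(f)$ have finite orbits. Standard facts quoted without reference can be found in \cite{Mil,DH1}.

\begin{prop}[\cite{MSS,Ly}]\label{stable}
Let $f_t$ be a holomorphic family of monic polynomials over a connected complex manifold, in which all critical orbits are bounded. Then $J(f_t)$ locally moves holomorphically, and if one of the maps is hyperbolic then so are all of them.
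\end{prop}

Let $N\subset\Poly$ be a ball, and let $U$ be a union of components of $\cH\cap N$ with $\emptyset\neq U\neq N$. We write $\partial U$ for the boundary relative to $N$. It is contained in $\partial\cH$ and consists of non-hyperbolic maps. Critical orbits are bounded on $\overline U$, so we have:

\begin{cor}\label{notdense}
The set $U$ is not dense in $N$, and $\partial U$ is not contained in a proper analytic subset of $N$.
\end{cor}

We will use the following observation several times.

\begin{lem}\label{graph}
In the setting of Proposition~\ref{stable}, let $w(t)\in K(f_t)$ be a holomorphic function. If $w(t)\in J(f_t)$ for one $t$, then this holds for all $t$.
\end{lem}

\begin{proof}
Let $\beta_t:\{|\zeta|>1\}\to\CC\setminus K(f_t)$ be the inverse B\"ottcher map, which is holomorphic in $t$. If $w(t_0)\in J(f_{t_0})$, choose $\zeta_k$ with $\beta_{t_0}(\zeta_k)\to w(t_0)$. The functions $\beta_t(\zeta_k)-w(t)$ are locally bounded, have no zeros, and tend to $0$ at $t_0$. By Hurwitz's theorem they tend to $0$ everywhere.
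\end{proof}

For an attracting point $z_0$ of period $p$ and multiplier $\lambda\neq 0$, we denote by
$$\kappa(z)=\lim_{j\to\infty}\lambda^{-j}\bigl(f^{pj}(z)-z_0\bigr)$$
the Koenigs coordinate on its basin.

\begin{lem}\label{indep}
On an open subset of $\cH$, the multiplier of one attracting cycle is not a function of the multiplier of another. If $a$, $a'$ are forward images of two different critical points, both attracted to $z_0$ under $f^p$, then $\kappa(a)/\kappa(a')$ is a meromorphic function which is not a function of $\lambda$ alone.
\end{lem}

\begin{proof}
Off countably many hypersurfaces, the critical orbits in the basin project to distinct points of its quotient torus. By a quasiconformal deformation of this marked torus \cite{MS} we can change $\lambda$ and keep the other multipliers. We can also move one marked point and keep $\lambda$ and the other marked points.
\end{proof}

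The next statement is a version of an argument of Branner and Hubbard \cite{BH}.

\begin{lem}\label{tworel}
Relations $f^k(c_i)=f^l(c_i)$ and $f^{k'}(c_j)=f^{l'}(c_j)$, with $i\neq j$, $k>l$ and $k'>l'$, cannot both hold on a hypersurface in $\Poly$.
\end{lem}

\begin{proof}
Give each $c_i$ weight $1$ and $b$ weight $d$. The $d-1$ critical values $v_i=f(c_i)$ are weighted homogeneous and vanish together only at the origin. Hence no two of them have a common factor. The leading forms of our relations are powers of $v_i$ and $v_j$, so the relations have no common factor either.
\end{proof}

\subsection{Statement of the results}

\begin{thm}\label{main}
Let $\cH$ be a hyperbolic component. For a dense set of maps in $\partial\cH$, all critical points but one converge to attracting cycles, and the remaining one either lands on a repelling cycle or lies in a parabolic basin. In particular, geometrically finite maps are dense in $\partial\cH$.

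If the critical points of the maps in $\cH$ all lie in immediate basins, then the maps of the second kind are by themselves dense. In particular, cusps are dense in $\partial\cH_d$.
\end{thm}

\begin{thm}\label{main2}
For $d\geq 3$, the maps whose distinguished fixed point is still attracting form an open and dense subset of $\partial\cH_d$.
\end{thm}

\begin{rem}
The parabolic basins in Theorem~\ref{main} contain one simple critical point. The first return map to a component of the immediate basin thus has degree two, and is conformally conjugate to $z+z^2$ on its parabolic basin (compare \cite{Sh,LY}).
\end{rem}

\subsection{Reduction to three propositions}

\begin{defn}
A pair $(N,U)$ as above is a \emph{window} of $\cH$ if the following hold.
\begin{enumerate}
\item The attracting cycles of the maps in $U$ extend to cycles depending holomorphically on $f\in N$. Each critical point \emph{belongs} to one of them: it converges to that cycle, with the same phase, for all $f\in U$.
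\item Each of these cycles is either attracting throughout $N$, or indifferent throughout $\partial U$.
\item Each critical point either lies in the attracting basin of its cycle throughout $N$, or does so nowhere on $\partial U$. In the second case we call it \emph{marginal}.
\end{enumerate}
\end{defn}

Every neighborhood of a point of $\partial\cH$ contains a window. Indeed, let $p$ be a common multiple of the attracting periods. By Corollary~\ref{notdense} the neighborhood contains a ball which meets $\partial\cH$ and on which the roots of $f^p(z)=z$ are simple. A component $U$ of its intersection with $\cH$ satisfies (1). The conditions ``this cycle is attracting'' and ``this critical point lies in the attracting basin of its cycle'' are open. Choose a point of $\partial U$ at which as many of them as possible hold, and pass to a small ball around it.

A window can be shrunk around any point of $\partial U$, and it has at least one marginal critical point.

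\begin{prop}\label{indiff}
Suppose a cycle $Z$ of a window is indifferent on $\partial U$. Then the other cycles are attracting on $N$, exactly one critical point belongs to $Z$, and $Z$ is parabolic for some map in $\partial U$.
\end{prop}

\begin{prop}\label{misiur}
Suppose a marginal critical point $c$ belongs to a cycle which is attracting on $N$. Then all cycles of the window are attracting on $N$, and $c$ is the only marginal critical point. Moreover, $c$ lands on a repelling cycle for some map in $\partial U$.
\end{prop}

\begin{prop}\label{cusp}
Suppose in addition that $c$ lies in the immediate basin of its cycle for the maps in $U$. Then some map in $\partial U$ has a parabolic cycle.
\end{prop}

Let us show how these imply the theorems.

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2}]
Take a window inside the given neighborhood. Either the hypothesis of Proposition~\ref{misiur} holds, or all marginal critical points belong to indifferent cycles and Proposition~\ref{indiff} applies. In both cases there is exactly one marginal critical point. A parabolic cycle of a map in $\partial U$ attracts a critical point, which must be the marginal one. Theorem~\ref{main} now follows from the three propositions.

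In $\cH_d$ with $d\geq 3$ at least two critical points belong to the fixed point. By Proposition~\ref{indiff} it is attracting throughout every window, which proves Theorem~\ref{main2}.
\end{proof}

\section{Local theory: perturbations of a Siegel disk}

In this section we prove Proposition~\ref{indiff}.

\subsection{The shape of the window}
Let $\lambda$ be the multiplier of $Z$. By Corollary~\ref{notdense}, $d\lambda\neq 0$ at some point of $\partial U$. Near this point we take coordinates $(\lambda,s)$ and shrink $N$ to a product. Since $U$ is open and closed in $\{|\lambda|<1\}$, we have
$$U=D^+\times S,\qquad \partial U=I\times S,$$
where $I$ is an arc of the unit circle and $D^+$ is a one-sided neighborhood of it. In particular $\partial U$ contains maps for which $Z$ is parabolic.

If another multiplier had modulus one on $I\times S$, it would be independent of $s$ there, and hence everywhere. This contradicts Lemma~\ref{indep}.

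It remains to rule out that two critical points belong to $Z$. Assume that they do. Let $F=F_{\lambda,s}$ be the iterate of $f$ by the period of $Z$, translated so that a point of $Z$ is at the origin. Let $a$, $a'$ be forward images of the two critical points which converge to $0$ under $F$ on $U$, and write $\kappa_a=\kappa(a)$. We will prove that
\begin{equation}\label{wronskian}
\kappa_a\,\partial_s\kappa_{a'}-\kappa_{a'}\,\partial_s\kappa_a\equiv 0,
\end{equation}
which contradicts Lemma~\ref{indep}. We may restrict $s$ to a line, so from now on $S$ is a disk.

Fix $\lambda_0=e^{2\pi i\theta}\in I$ with $\theta$ Diophantine. Let $\Delta_s$ be the Siegel disk of $F_{\lambda_0,s}$, and let
$$\phi_s:\Delta_s\to\{|z|<\rho(s)\},\qquad \phi_s'(0)=1,$$
be its linearizing coordinate. By Proposition~\ref{stable} the Julia set moves holomorphically over $\{\lambda_0\}\times S$. Hence $\bD=\{(s,z):z\in\Delta_s\}$ is open, and $\phi_s(z)=\lim\frac1n\sum_{j<n}\lambda_0^{-j}F^j(z)$ is holomorphic on it. Lemma~\ref{graph} gives:

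\begin{cor}\label{stay}
Let $t\mapsto(s(t),w(t))$ be a holomorphic map on a connected manifold, with $w(t)\in K(F_{\lambda_0,s(t)})$. If its image meets $\bD$, then it is contained in $\bD$.
\end{cor}

On compact subsets of $\bD$ we use $\phi_s$ as the coordinate, also for the maps $F_{\lambda,s}$ with $\lambda$ near $\lambda_0$. We write $\lambda=\lambda_0e^\delta$.

\begin{lem}\label{average}
Uniformly on compact subsets of $\bD$, we have
$$F^k_{\lambda,s}(z)=\lambda^kz\,(1+O(k\delta))$$
when $k|\delta|$ is small. The error is $o(k\delta)$ as $k\to\infty$ and $k\delta\to 0$.
\end{lem}

\begin{proof}
We have $F_{\lambda,s}(z)=\lambda z+\delta V_s(z)+O(\delta^2)$ with $V_s(z)=O(z^2)$. Therefore
$$\lambda^{-k}F^k_{\lambda,s}(z)=z+\delta\sum_{j<k}\lambda_0^{-j-1}V_s(\lambda_0^jz)+O(k^2\delta^2).$$
The sum is $o(k)$ because $\theta$ is irrational and $V_s$ has no linear term. The error vanishes at $z=0$, so the Schwarz lemma allows us to divide by $z$.
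\end{proof}

\subsection{Boundary values of the Koenigs coordinate}

\begin{lem}\label{stolz}
Let $\lambda\to\lambda_0$ non-tangentially in $D^+$, and let $L\subset\bD$ be compact. Then $L$ eventually lies in the basin of $0$, and $\kappa\to\phi_s$ uniformly on $L$. Orbits starting in $L$ enter any given neighborhood of $0$ within $O(1/|\delta|)$ iterates.
\end{lem}

\begin{proof}
We have $\Re\delta\leq-2c|\delta|$ for some $c>0$. By Lemma~\ref{average}, for a large fixed $k$ and small $\delta$, the map $F^k$ is univalent on $|z|\leq r$ and satisfies $|F^k(z)|\leq e^{-ck|\delta|}|z|$ there. This proves the first and the last claims, and shows that $\kappa$ is univalent on this disk. Any limit of $\kappa$ is tangent to the identity and commutes with the rotation by $\theta$, so it is the identity.
\end{proof}

\begin{lem}\label{values}
For almost every $\lambda_0\in I$, the functions $\kappa_a(\lambda,\cdot)$ converge locally uniformly on $S$ to a function $K_a$ as $\lambda\to\lambda_0$ non-tangentially. Moreover, one of the following holds:
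\begin{enumerate}
\item $|K_a(s)|=\rho(s)$ for all $s$;
\item there is $j$ such that $F^j_{\lambda_0,s}(a)\in\Delta_s$ and $\phi_s(F^j_{\lambda_0,s}(a))=\lambda_0^jK_a(s)$ for all $s$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $s_0$ and a small closed disk around $0$ in $\Delta_{s_0}$. Let $j(\lambda)$ be the first time at which the orbit of $a$ under $F_{\lambda,s_0}$ enters this disk. For a sequence $\lambda_k=\lambda_0e^{\delta_k}$ tending to $\lambda_0$ non-tangentially, consider
$$w_k(\zeta,s)=F^{j(\lambda_k)}_{\lambda,s}(a),\qquad\text{where }\lambda=\lambda_0e^{|\delta_k|\zeta}.$$
These functions take values in filled Julia sets, so they form a normal family on $\{\Re\zeta<0\}\times S$. By Corollary~\ref{stay}, every limit function $w$ satisfies $w(\zeta,s)\in\Delta_s$.

Consequently, let $\lambda,\lambda'$ be near $\lambda_0$ in a given Stolz angle, with $1/2\leq|\delta'/\delta|\leq 2$, and let $s$ range over a compact set. Then the points $F_{\lambda',s}^{j(\lambda)}(a)$ stay in a compact subset of $\bD$. Lemma~\ref{stolz} gives $j(\lambda')\leq j(\lambda)+C/|\delta|$, and summing a geometric series gives $j(\lambda)\leq C/|\delta|$. Hence $\kappa_a=\lambda^{-j}\kappa(F^j(a))$ is bounded in each Stolz angle, locally uniformly in $s$.

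Apply Privalov's local Fatou theorem \cite[Ch.~XIV]{Zy} for a countable dense set of $s$, and then Vitali's theorem. This shows that $K_a$ exists for almost every $\lambda_0$.

Fix such a $\lambda_0$. We may assume that $j(\lambda_k)|\delta_k|$ tends to a limit $A$. Then
$$e^{A\Re\zeta}\,|K_a(s)|=|\phi_s(w(\zeta,s))|<\rho(s).$$
Letting $\zeta\to 0$, we obtain $|K_a|\leq\rho$.

Suppose that $|K_a(s)|<r<\rho(s)$ for some $s$. Let $\lambda$ move along a short radial segment ending at $\lambda_0$, and choose $j$ so that at its initial point $F^j(a)$ lies inside the circle $|z|=r$. Along the segment, $|\kappa(F^j(a))|\leq|\kappa_a|$ is smaller than the minimum of $|\kappa|$ on this circle, by Lemma~\ref{stolz}. So $F^j(a)$ never crosses the circle, and $F^j_{\lambda_0,s}(a)\in\Delta_s$. By Corollary~\ref{stay} this holds for all $s$, and Lemma~\ref{stolz} gives the formula in (2).
\end{proof}

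\subsection{Explosion of nearby parabolic points}
Our next goal is to show that $|K_a|/\rho$ does not depend on $s$ in case (2) either. The reason is that periodic points sweep across the Siegel disk when $\lambda$ is near a root of unity, and the orbit of $a$ has to avoid them.

Let $p_n/q_n$ be the convergents of $\theta$, put $\lambda_n=e^{2\pi ip_n/q_n}$, and write $q=q_n$. Consider the parameters
$$\lambda=\lambda_ne^{\eps/q},\qquad|\eps|\leq 1/q.$$
They satisfy $\delta=O(q^{-2})$. By Lemma~\ref{average}, on compact subsets of $\bD$,
\begin{equation}\label{orbits}
F^k_{\lambda,s}(z)=\lambda^kz\,(1+o(1/q))\quad\text{for }0\leq k\leq q.
\end{equation}
In particular $F^q_{\lambda,s}(z)/z-1=\eps+o(1/q)$. By Rouch\'e's theorem,
\begin{equation}\label{en}
F^q_{\lambda,s}(z)/z-1=(\eps-e_n(z,s))\,(1+o(1))
\end{equation}
for a holomorphic function $e_n=o(1/q)$. Thus a point $z\neq 0$ is fixed by $F^q_{\lambda,s}$ exactly when $\eps=e_n(z,s)$.

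\begin{lem}\label{lower}
For each $s$ and each $0<r<\rho(s)$ there is $C$ such that $\max_{|z|\leq r}|e_n(z,s)|\geq C^{-q}$ for all large $n$.
\end{lem}

\begin{proof}
We use Douady's polynomial-like perturbation argument \cite{DH2}. Let $\sigma$ denote the maximum, let $F=F_{\lambda_n,s}$, and let $D=\deg F$. Fix points $x_1,\dots,x_D$ with distinct moduli in $(0,r)$. By (\ref{en}), both $F^q(x_i)-x_i$ and $(F^q)'(x_i)-1$ are $O(\sigma)$.

Consider the $Dq$ points $F^k(x_i)$, $0\leq k<q$, in the original coordinate. By (\ref{orbits}), the distance from any of them to its $l$-th nearest neighbor is at least $cl/q$. So the product of its distances to all the others is at least $c_1^q$.

By Hermite interpolation there is a polynomial $h$ with prescribed values and derivatives of size $O(\sigma)$ at these points, which is $O(C^q\sigma)$ on a fixed large disk. We can choose the data so that each $x_i$ is an attracting periodic point of $F+h$. If $\sigma^{1/q}\to 0$ along a subsequence, then $F+h$ is eventually polynomial-like of degree $D$ and has $D$ attracting cycles. This is impossible, as each of them attracts one of the $D-1$ critical points.
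\end{proof}

Choose a countable dense set $S'\subset S$ such that, for every $n$, the multiplicity of $0$ as a fixed point of $F^q_{\lambda_n,s}$ is locally constant near each point of $S'$.

\begin{lem}\label{profile}
After passing to a subsequence, the following holds for each $s\in S'$. There is a convex piecewise linear function $u_s\leq 0$ on $(-\infty,\log\rho(s))$, with positive integer slopes, such that
$$\frac1q\log|e_n(z,s)|\longrightarrow u_s(\log|z|).$$
The convergence is locally uniform away from $0$ and from the circles which correspond to the corners of $u_s$.
\end{lem}

\begin{proof}
The zeros of $e_n(\cdot,s)$ are those of $F^q_{\lambda_n,s}(z)/z-1$. The multiplicity at $0$ is a positive multiple of $q$. By (\ref{orbits}) the other zeros form cycles of exact period $q$, each within $o(1)$ of a circle.

By Jensen's formula and Lemma~\ref{lower}, a compact set contains $O(q)$ zeros. So along a subsequence the zeros accumulate only at $0$ and on a discrete set of circles. The circular means of $q^{-1}\log|e_n|$ then converge to a function $u_s$ of the stated form.

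Between these circles the functions $q^{-1}\log|e_n|$ are negative and harmonic, with bounded means, so they form a normal family. The image of a periodic point is periodic for the same parameter. Hence every limit function is invariant under the rotation by $\theta$, and so equals its circular mean. A diagonal argument takes care of all $s\in S'$.
\end{proof}

By the maximum principle we also have, with no exceptional circles,
\begin{equation}\label{usc}
\limsup\frac1q\log|e_n(z_n,s)|\leq u_s(\log|z|)\quad\text{whenever }z_n\to z.
\end{equation}

\begin{lem}\label{translate}
The function $t\mapsto u_s(t+\log\rho(s))$ is the same for all $s\in S'$. On $S'$, the function $\log\rho$ agrees with a harmonic function on $S$.
\end{lem}

\begin{proof}
Fix $s_0\in S'$. For small negative $\eps$, the equation $e_n(z,s_0)=\eps$ has a solution which tends to $0$ with $\eps$. It is a periodic point of a map in $U$. All periodic points move holomorphically over the simply connected set $U$. So this solution extends to a nonzero periodic point $z_n(\eps,s)$, defined for $-1/q\leq\eps<0$ and holomorphic in $s\in S$. By the choice of $S'$, as $\eps\to 0$ it tends to $0$ for $s$ near $s_0$, and therefore for all $s$.

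Let $s\in S'$ and $\ell<\sup u_s$, and define $\tau(\ell,s)$ by $u_s(\tau)=\ell$. As $\eps$ decreases from $0$ to $-e^{q\ell}$, the point $z_n(\eps,s)$ starts at the origin and satisfies $e_n=\eps$. For large $n$ it cannot cross a non-exceptional circle on which $u_s>\ell$. By (\ref{usc}) its endpoint cannot accumulate where $u_s<\ell$. Hence
$$\log|z_n(-e^{q\ell},s)|\longrightarrow\tau(\ell,s).$$
By Corollary~\ref{stay}, any limit of the functions $z_n(-e^{q\ell},\cdot)$ has its whole graph in $\bD$. By (\ref{usc}), $\sup u_{s'}\geq\ell$ for all $s'\in S'$. So $\ell_*=\sup u_s$ does not depend on $s$. The limit function has no zeros by Hurwitz's theorem, so $\tau(\ell,\cdot)$ extends to a harmonic function on $S$ for each $\ell<\ell_*$.

The difference quotients of $\tau$ in $\ell$ are harmonic functions of $s$ with values in $[0,1]$. The left derivative $\partial_\ell\tau$ therefore extends from $S'$ to a harmonic function on $S$. Its values on $S'$ are reciprocals of integers, so it is constant in $s$. Thus $\tau(\ell,s)-\tau(\ell,s_0)$ does not depend on $\ell$. Letting $\ell\to\ell_*$, we see that it equals $\log\rho(s)-\log\rho(s_0)$.
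\end{proof}

\begin{lem}\label{pinned}
The ratio $|K_a|/\rho$ is constant on $S'$.
\end{lem}

\begin{proof}
We may assume that we are in case (2) of Lemma~\ref{values} and that $K_a\not\equiv0$. Suppose the ratio is not constant. By Lemma~\ref{translate} there is a small disk $S_1\subset S$ such that $F^j_{\lambda_0,s}(a)$ keeps a definite distance from $0$ and from the exceptional circles for $s\in S_1\cap S'$.

By Rouch\'e's theorem the equation
$$\eps=e_n\bigl(F^j_{\lambda,s}(a),s\bigr),\qquad\lambda=\lambda_ne^{\eps/q},$$
has a solution $\eps_n(s)\neq0$ which is holomorphic on $S_1$. At this parameter $F^j(a)$ is a nonzero periodic point, so the parameter is not in $U$. Hence $\Re\eps_n\geq 0$ on $S_1$.

By the Schwarz lemma, $|\eps_n(s)/\eps_n(s')|$ is bounded in $n$ for any $s,s'\in S_1$. On the other hand, for $s\in S_1\cap S'$,
$$\frac1q\log|\eps_n(s)|\longrightarrow u_s(\log|K_a(s)|).$$
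So the right side does not depend on $s$. By Lemma~\ref{translate}, $\log|K_a|-\log\rho$ is constant on $S_1\cap S'$, and by harmonicity on all of $S'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{indiff}]
Apply Lemmas~\ref{values} and~\ref{pinned} to $a$ and to $a'$. For almost every $\lambda_0\in I$, the functions $K_a$ and $K_{a'}$ are linearly dependent. So for each $s$ the left side of (\ref{wronskian}) has non-tangential limit $0$ almost everywhere on $I$. It vanishes identically by Privalov's uniqueness theorem \cite[Ch.~XIV]{Zy}.
\end{proof}

\section{Global theory: moving a critical orbit to the boundary of a basin}

In this section we prove Proposition~\ref{misiur}. Let $Z$ be the cycle to which $c$ belongs, and fix $f_0\in\partial U$. We shrink $N$ around $f_0$ as needed. Constants are uniform in $f\in\overline U$.

\subsection{A nest of puzzle pieces}
Let $B$ be a component of the immediate basin of $Z$. Roesch and Yin \cite{RY} proved that every component of a bounded attracting basin of a polynomial is a Jordan domain. So the first return map to $\overline B$ is conjugate to a Blaschke product which expands the unit circle.

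\begin{lem}\label{nest}
There are an iterate $F=f^m$, a repelling fixed point $x\in\partial B$ of $F$, and Jordan domains $P_0\Supset P_1\Supset\cdots$, all depending continuously on $f\in\overline U$, with the following properties.
\begin{enumerate}
\item The maps $F:P_{n+1}\to P_n$ are conformal, and $\bigcap P_n=\{x\}$.
\item The boundary of $P_n$ consists of an arc in $B$, two external ray segments, an arc of an equipotential, and two iterated preimages of a repelling periodic point $y$.
\item The iterates $F^k(\partial P_0)$, $k\geq 1$, avoid $\overline P_0$.
\item Let $Y$ be the set of points of $P_0$ which never return to $P_0$ under $F$. In the hyperbolic metric of $P_0$, every point is within a bounded distance of a disk of definite radius contained in $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
We start with $f=f_0$. Choose a repelling periodic point $y\in\partial B$ which is not on a critical orbit. A periodic external ray lands at $y$. Let $F$ be an iterate which fixes $B$, $y$ and this ray.

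Let $T\subset B$ be a closed disk, round in the Blaschke model, which contains the critical values of $F|_B$ in its interior. Put $T_n=B\cap F^{-n}(T)$. The successive pull-backs of a suitable segment crossing $T_1\setminus T$ form an arc from $\partial T$ to $y$. Together with $y$ and the ray it forms a curve $\Gamma$. If $G$ denotes the Green's function, then
$$X=T\cup\Gamma\cup\{G\geq 1\}$$
is forward invariant.

The pull-backs of $\Gamma$ through the points of $F^{-n}(y)\cap\partial B$ cut the region $F^{-n}\{G<1\}\setminus T_n$ into Jordan domains, the sectors of depth $n$. A point $x\in\partial B$ which is not a preimage of $y$ lies in a nested sequence of sectors $S_n(x)$. The preimages of $y$ are dense in $\partial B$, so the closed sectors of distinct points are eventually disjoint.

Hence we can choose a repelling cycle of $F$ in $\partial B$ whose closed sectors of large depth contain no critical points of $F$ and avoid $X$. By the argument principle these sectors are mapped conformally onto one another. Let $x$ be a point of this cycle and $n_0$ a large depth. Let $k\geq n_0$ be a large multiple of the period of $x$. Put $P_n=S_{n_0+kn}(x)$, and replace $F$ by $F^k$. Then $P_1\Subset P_0$, which gives (1), and (2) is clear. Since $F(\partial P_0)\subset X$, we have (3).

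To prove (4), note that for small $\eta$ a point $z$ with $\dist(z,X)\leq\eta|z-y|$ in a bounded region never enters $\overline P_0$. Indeed, it follows $\Gamma$ away from $y$ in the linearizing coordinate. It then follows a compact part of $X\setminus\{y\}$, which lies in the Fatou set, into $T$ or $\{G>1\}$.

Let $y^\pm$ be the two points of $\partial P_0\cap J$. Since $F$ is locally injective at $y^\pm$, the set $Y$ contains all $z\in P_0$ with
$$\dist(z,\partial P_0)\leq\eta'\dist(z,\{y^+,y^-\}).$$
Any other point near $y^+$ or $y^-$ is joined to this region by an arc of a circle around that vertex, of bounded hyperbolic length. The remaining points form a relatively compact subset of $P_0$. This proves (4).

The construction involves only finitely many compact arcs in the Fatou set, which avoid the relevant critical points, and the linearizations at $x$ and $y$. So it persists near $f_0$ with uniform constants.
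\end{proof}

\begin{lem}\label{area}
There is $\vartheta<1$ such that the set of points whose $f$-orbits meet $P_n$ has area $O(\vartheta^n)$.
\end{lem}

\begin{proof}
Taking preimages under $f^i$, $i<m$, raises a small area at worst to a fixed power. So it suffices to treat $E_n=\bigcup_{k\geq0}F^{-k}(P_n)$.

The forward orbit of $\partial P_n$ avoids $P_n$. Hence each component $Q$ of $E_n$ is mapped properly onto $P_n$ by its first entry map $F^k$, and the disks $Q,F(Q),\dots,F^k(Q)$ are disjoint. Therefore
$$\pi=F^{k+n}:Q\to P_0$$
has uniformly bounded degree. A point of $\pi^{-1}(Y)$ never enters $P_{n+1}$, since otherwise it would visit $P_0$ after time $k+n$.

By Lemma~\ref{nest}(4) and the bound on the degree, every point of $Q$ is within a bounded hyperbolic distance of a disk of definite radius in $\pi^{-1}(Y)$. By the Koebe distortion theorem, $\pi^{-1}(Y)$ occupies a definite fraction of the area of $Q$. Thus $\area E_{n+1}\leq(1-c_0)\area E_n$ with $c_0>0$.
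\end{proof}

\subsection{The critical orbit passes close to $x$}
Let $V$ be a union of small disks around the points of the $f_0$-orbit of $x$, such that $f$ is univalent near $\overline V$ and $f(V)\Supset V$. Let $\gamma=\gamma_f:V\to V$ be the inverse branch.

Choose a Jordan domain $W\Subset B\cap V\cap P_0$ near $x$ which contains a point $w$ together with $\gamma^m(w)$. Let $W'\subset W$ be a small closed disk around $w$. For all $f\in N$, the set $\overline W$ lies in the basin of $Z$, and its forward orbit keeps a definite distance from the cycle of $x$. The sets $\gamma^k(W)$ converge to this cycle.

\begin{lem}\label{hit}
There are maps $f\in U$ arbitrarily close to $f_0$ such that
\begin{equation}\label{jump}
f^{j-1}(c)\notin V\quad\text{and}\quad f^j(c)\in\gamma^k(W')
\end{equation}
for some $j\geq 1$ and some arbitrarily large $k$.
\end{lem}

\begin{proof}
Let $k_1$ be a large multiple of $m$, and let $D_1$ be a closed disk in the interior of $\gamma_{f_0}^{k_1}(W')\subset B$. Let $\Omega\Subset B$ be a Jordan domain containing $D_1$ and the point $z_0\in Z\cap B$. For $f$ in a small ball $N'$ around $f_0$, the set $\overline\Omega$ lies in the basin of $Z$ and $D_1\subset\gamma_f^{k_1}(W')$.

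It suffices to find $f\in U\cap N'$ for which the orbit of $c$ meets $D_1$. Indeed, $c\notin V$, so we can trace the orbit back to its last entry into $V$.

Suppose there is no such $f$. Let $h$ be the continuous function which equals $1$ on $D_1$, vanishes outside $\Omega$, and is harmonic in between. It is subharmonic off $D_1$. Since $c$ is marginal, $h(f^j(c))$ vanishes near $\partial U$. So the function equal to $h(f^j(c))$ on $U$ and to $0$ elsewhere is plurisubharmonic on $N'$.

Let $j\to\infty$ along the appropriate residue class. We find that $h(z_0(f))\cdot\mathbf 1_U(f)$ satisfies the sub-mean value inequality on balls in $N'$. Here $h(z_0(f))$ is continuous and positive.

By Corollary~\ref{notdense} there is a ball disjoint from $U$ which touches $\overline U$ at a point of $N'$. A small ball centered at a point of $U$ very near the point of contact has at least a third of its volume outside $U$. This contradicts the inequality.
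\end{proof}

\subsection{The surgery}
We say that an orbit \emph{jumps} when it passes in one step from $\CC\setminus V$ into $\gamma^k(W)$. For large $k$ an orbit jumps at most once. After a jump it stays in $V$ until it reaches $W$, and from then on it keeps away from the cycle of $x$.

\begin{lem}\label{surgery}
Let $f\in U$ be near $f_0$ and satisfy (\ref{jump}) with $k$ large. Then there are $f'\in U$ and a homeomorphism $h$ of $\CC$ such that:
\begin{enumerate}
\item $f'$ satisfies (\ref{jump}) with the same $j$ and with $k+m$ in place of $k$;
\item $\|h-\id\|_\infty$ and the distance from $f$ to $f'$ are $O(\vartheta_1^k)$, where $\vartheta_1<1$;
\item $h\circ f=f'\circ h$ except at the points which jump at the next step, and $h$ is conformal near the attracting cycles.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a quasiconformal homeomorphism $\varphi$ supported in $\gamma^k(W)$ which sends $f^j(c)$ to $\gamma^{k+m}(w)$. By the choice of $W$ we can do this with uniformly bounded dilatation, and join $\varphi$ to the identity through maps of the same type. Put
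$$\tilde f=f\text{ on }V,\qquad\tilde f=\varphi\circ f\text{ on }\CC\setminus V.$$
This map is quasiregular, since $f(\partial V)$ avoids $\gamma^k(W)$.

Each orbit of $\tilde f$ jumps at most once, so $\tilde f$ preserves a Beltrami form of bounded dilatation. The form is supported on points whose $f$-orbits meet $\gamma^k(W)$, and hence meet $P_{\lfloor k/m\rfloor}$. By Lemma~\ref{area} the support has exponentially small area.

Let $h(z)=z+O(1/z)$ solve the Beltrami equation. The standard $L^p$ estimate, for some $p>2$, bounds $\|h-\id\|_\infty$ by a power of this area. The map $f'=h\circ\tilde f\circ h^{-1}$ is a monic centered polynomial, whose critical points we mark by $h$. This gives (2) and (3).

Every critical orbit of $\tilde f$ either coincides with that of $f$ or enters $W$, so $f'$ is hyperbolic. The isotopy of $\varphi$ joins $f$ to $f'$ through hyperbolic maps in $N$, so $f'\in U$.

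The $\tilde f$-orbit of $c$ jumps at time $j$ to $\gamma^{k+m}(w)$, and arrives at $w$ after $k+m$ further steps, staying well inside $V$. The point $f^{j-1}(c)$ is close to a non-periodic preimage of the cycle of $x$, and so has a definite distance from $V$. Since $h$ is close to the identity and $h(w)\in W'$, we obtain (1).
\end{proof}

Start with a map given by Lemma~\ref{hit} and apply Lemma~\ref{surgery} repeatedly. The errors are summable and their sum is as small as we like. So the maps $f_1,f_2,\ldots\in U$ converge to some $f_*\in N$, and the compositions of the maps $h$ converge uniformly to a continuous map.

The point $f_*^j(c)$ lies on the cycle of $x$, so $f_*\in\partial U$. The multipliers of the attracting cycles never change, so these cycles are attracting for $f_*$, and therefore throughout $N$.

Consider any other critical point. If its orbit jumps at only finitely many stages, then the limit of the conjugacies shows that it converges to its attracting cycle under $f_*$. Suppose it jumps at infinitely many stages. Once it has jumped at some time, it can jump at later stages only at the same or an earlier time. So the time of the jump is eventually constant, and under $f_*$ the orbit lands on the cycle of $x$.

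We have shown that all marginal critical points of $f_*$ land on a repelling cycle.

\subsection{There is only one marginal critical point}\label{onlyone}
Let $x'(f)$ be the point of the cycle of $x$ with $x'(f_*)=f_*^j(c)$, and put
$$\Phi(f)=f^j(c)-x'(f).$$
This function does not vanish identically. The map $f_n$ is a zero of a function
$$\Phi_n(f)=f^j(c)-\gamma_f^{k_n}(w_n),\qquad w_n\in W',$$
and $\Phi_n\to\Phi$ uniformly near $f_*$. At the zeros of $\Phi_n$ the point $c$ is attracted to $Z$, so these zeros avoid $\partial U$.

Choose a polydisk $\Pi'\times D$ centered at $f_*$, with $D$ a disk, as in the Weierstrass preparation theorem for $\Phi$. The component $\Sigma_n$ of $\{\Phi_n=0\}$ through $f_n$ in this polydisk is a branched covering of $\Pi'$ of bounded degree, and it is contained in $U$. A subsequence converges to a hypersurface $\Sigma\subset\{\Phi=0\}\cap\overline U$ passing through $f_*$.

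On $\Sigma$ all critical orbits are bounded, and so form normal families. A critical point which lands on a repelling cycle at $f_*$ therefore does so identically on an irreducible component of $\Sigma$ through $f_*$. By Lemma~\ref{tworel}, $c$ is the only such point. This completes the proof of Proposition~\ref{misiur}.

\section{Parabolic parameters on the boundary}

We now prove Proposition~\ref{cusp}. We keep the notation of the previous section, and assume that no map in $\partial U$ has a parabolic cycle. The idea is that, as $f$ moves along the boundary, the point $c$ would have to collide with a repelling periodic point.

\subsection{The critical point lies on the boundary of the immediate basin}
We claim that for $f_*$ the point $c$ lies on the boundary of a component $B'$ of the immediate basin of $Z$.

Otherwise the boundaries of these components form an invariant compact set without critical points. Since $f_*$ is subhyperbolic, this set is expanding \cite{Ma}. It therefore persists as a union of Jordan curves in the Julia set, which separate $Z$ from $c$. Then $c$ is not in the immediate basin for any nearby map, contrary to our hypothesis.

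Increasing $j$, we may assume that $f_*^j(c)=x$. The pieces $P_n$ shrink to $x$, so $B$ is the only bounded Fatou component with $x$ on its boundary. Hence $f_*^j(B')=B$.

The orbit of $c$ meets no other critical point. So we can choose $n_1$ such that the component $Q$ of $f^{-j}(P_{n_1})$ containing $c$ is mapped onto $P_{n_1}$ with degree two, branched only at $c$. This persists for $f$ near $f_*$.

\subsection{A continuum in the boundary}
Let $D$ be the disk through $f_*$ from \S\ref{onlyone}. The hypersurfaces $\Sigma_n$ meet it at points of $U$ which tend to $f_*$.

Join $w_n$ to $w$ in $W'$, and then $w$ to $\gamma^m(w)$ in $W$. The pull-backs of the latter arc by the powers of $\gamma^m$ form a path converging to the cycle of $x$. Follow a root $f\in D$ of the equation which places $f^j(c)$ on this path. All maps so obtained are hyperbolic, so we get a path in $U\cap D$ converging to $f_*$.

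The component of $U\cap D$ containing this path is simply connected, by the maximum principle and Proposition~\ref{stable}. Its boundary is thus connected, and contains arbitrarily small non-degenerate continua through $f_*$. Let $\cC\subset\partial U\cap D$ be one of them. The zeros of $\Phi$ in $D$ are isolated, so there are $f_{**}\in\cC$ and $n>n_1$ with
\begin{equation}\label{outside}
f_{**}^j(c)\notin\overline{P_n}.
\end{equation}

For $f\in\cC$, every periodic external ray lands at a repelling point. By \cite{DH1} the ray and its landing point depend continuously on $f\in\cC$. The same holds for periodic arcs in the immediate basin, as we now check.

Enlarge the disk $T$ so that the attracted critical orbits of $f_*$ avoid $B\setminus\operatorname{int}T$, and let $T_k$ be its successive pull-backs in $B$. The attracted critical points which reach $T$ do so in bounded time, and $c$ never does. So if $\cC$ is small, then for all $f\in\cC$ each annulus $T_{k+1}\setminus T_k$ is an unbranched covering of the previous one and depends continuously on $f$.

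A periodic arc is made of the pull-backs of one fundamental segment, so it moves continuously. It lands at a periodic point which is repelling or parabolic, and hence repelling. The landing is then stable.

\subsection{The collision}
For $f_*$, choose periodic points $\xi^+,\xi^-\in\partial B'\cap Q$ on the two sides of $c$, not on the cycle of $y$. Choose them so close to $c$ that $\eta^\pm=f_*^j(\xi^\pm)$ lie in $\partial B\cap P_n$, on the two sides of $x$.

A periodic ray and a periodic arc in $B$ land at each of $\eta^\pm$. Close these up by an arc in $T$ and an arc of an equipotential, to form a loop $\Lambda$ which winds once around $x$. By the preceding paragraphs $\Lambda$ moves continuously over $\cC$. It lies in the union of $B$, the basin of infinity and the two repelling points $\eta^\pm(f)$. The points $\xi^\pm(f)$ move continuously as well.

Distinct repelling cycles cannot merge, and the Julia points of $\partial P_n$ are preimages of $y$. So $\eta^\pm(f)\in P_n$ and $\xi^\pm(f)\in Q$ for all $f\in\cC$.

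The two rays of $\Lambda$ have angles between those of the rays bounding $P_n$, and the inner part of $\Lambda$ is a crosscut of $B$ with endpoints on $\partial B\cap P_n$. Hence $\Lambda$ can be pushed into $P_n$ within $B$ and the basin of infinity. It follows from (\ref{outside}) that $\Lambda$ does not wind around $f_{**}^j(c)$, whereas it winds once around $f_*^j(c)=x$.

Since $\cC$ is connected, $f^j(c)\in\Lambda$ for some $f\in\cC$. The orbit of $c$ is bounded and is not attracted to $Z$, so for one of the two signs
$$f^j(c)=\eta^\pm(f)=f^j(\xi^\pm(f)).$$
But $c$ is the only preimage of $f^j(c)$ in $Q$. Thus $c=\xi^\pm(f)$ is a repelling periodic point and a critical point, which is absurd. This proves Proposition~\ref{cusp}, and with it Theorem~\ref{main}. \qed

\begin{thebibliography}{GWW}

\bibitem[ABC]{ABC} A.~Avila, X.~Buff, A.~Ch\'eritat, \emph{Siegel disks with smooth boundaries}, Acta Math. 193 (2004), 1--30.

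\bibitem[BH]{BH} B.~Branner, J.~H.~Hubbard, \emph{The iteration of cubic polynomials, Part I}, Acta Math. 160 (1988), 143--206.

\bibitem[BC]{BC} X.~Buff, A.~Ch\'eritat, \emph{Upper bound for the size of quadratic Siegel disks}, Invent. Math. 156 (2004), 1--24.

\bibitem[CWY]{CWY} J.~Cao, X.~Wang, Y.~Yin, \emph{Boundary of the central hyperbolic component II: boundary extension theorem}, preprint, 2025.

\bibitem[DH1]{DH1} A.~Douady, J.~H.~Hubbard, \emph{\'Etude dynamique des polyn\^omes complexes I, II}, Publ. Math. Orsay, 1984--85.

\bibitem[DH2]{DH2} A.~Douady, J.~H.~Hubbard, \emph{On the dynamics of polynomial-like mappings}, Ann. Sci. \'Ec. Norm. Sup. 18 (1985), 287--343.

\bibitem[DLZ]{DLZ} D.~Dudko, Y.~Luo, R.~Zhang, \emph{Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials}, arXiv:2610.37468.

\bibitem[GWW]{GWW} Y.~Gao, X.~Wang, Y.~Wang, \emph{Boundary of the central hyperbolic component I: dynamical properties}, preprint, 2025.

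\bibitem[IS]{IS} H.~Inou, M.~Shishikura, \emph{The renormalization for parabolic fixed points and their perturbation}, preprint, 2006.

\bibitem[LY]{LY} O.~Lanford III, M.~Yampolsky, \emph{The fixed point of the parabolic renormalization operator}, arXiv:1108.2801.

\bibitem[Luo]{Luo} Y.~Luo, \emph{On geometrically finite degenerations I: boundaries of main hyperbolic components}, J. Eur. Math. Soc.

\bibitem[Ly]{Ly} M.~Lyubich, \emph{Some typical properties of the dynamics of rational maps}, Russian Math. Surveys 38 (1983), 154--155.

\bibitem[Ma]{Ma} R.~Ma\~n\'e, \emph{On a theorem of Fatou}, Bol. Soc. Brasil. Mat. 24 (1993), 1--11.

\bibitem[MSS]{MSS} R.~Ma\~n\'e, P.~Sad, D.~Sullivan, \emph{On the dynamics of rational maps}, Ann. Sci. \'Ec. Norm. Sup. 16 (1983), 193--217.

\bibitem[Mc1]{Mc1} C.~McMullen, \emph{Cusps are dense}, Ann. of Math. 133 (1991), 217--247.

\bibitem[Mc2]{Mc2} C.~McMullen, \emph{Rational maps and Teichm\"uller space}, in: Linear and Complex Analysis Problem Book 3, Lecture Notes in Math. 1574, Springer, 1994.

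\bibitem[MS]{MS} C.~McMullen, D.~Sullivan, \emph{Quasiconformal homeomorphisms and dynamics III}, Adv. Math. 135 (1998), 351--395.

\bibitem[Mil]{Mil} J.~Milnor, \emph{Dynamics in one complex variable}, 3rd ed., Princeton Univ. Press, 2006.

\bibitem[PT]{PT} C.~L.~Petersen, Tan Lei, \emph{Analytic coordinates recording cubic dynamics}, in: Complex Dynamics: Families and Friends, A K Peters, 2009.

\bibitem[Ro]{Ro} P.~Roesch, \emph{Hyperbolic components of polynomials with a fixed critical point of maximal order}, Ann. Sci. \'Ec. Norm. Sup. 40 (2007), 901--949.

\bibitem[RY]{RY} P.~Roesch, Y.~Yin, \emph{Bounded critical Fatou components are Jordan domains for polynomials}, Sci. China Math. 65 (2022), 331--358.

\bibitem[Sh]{Sh} M.~Shishikura, \emph{Bifurcation of parabolic fixed points}, in: The Mandelbrot Set, Theme and Variations, Cambridge Univ. Press, 2000.

\bibitem[Yo]{Yo} J.-C.~Yoccoz, \emph{Petits diviseurs en dimension 1}, Ast\'erisque 231 (1995).

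\bibitem[Zy]{Zy} A.~Zygmund, \emph{Trigonometric series}, Vol.~II, Cambridge Univ. Press, 1959.

\end{thebibliography}

\end{document}
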